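\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\IM}{\mathrm{IM}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Norm}{N}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Separated point-line matchings and the $7/6$ barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the exponent $2/3$ in the minimal distance problem remains sharp for sets of $n$ points with mutual distances at least $n^{-1/2-o(1)}$. This is the case on which the upper bound $n^{-7/6+o(1)}$ for Heilbronn's triangle problem depends, and the earlier extremal examples do not cover it.

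More generally, we construct one separated set in which every point lies on about $t$ lines with spread-out directions, each at distance $(n^2t)^{-1/3-o(1)}$ from the other points, simultaneously for all $1\le t\le n$. The exponent is optimal for every $t$. The construction also determines the exponent of the largest subset of $\F_q^2$ with $t$ tangent lines at each point, for all primes $q$. It uses a balanced grid over a number field, a convex shell in the other real embeddings, and tangent lines obtained by Diophantine approximation.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Induced matchings and the minimal distance problem}

A family of point--line pairs $(p_1,\ell_1),\dots,(p_n,\ell_n)$ is an \emph{induced matching} if $p_i\in\ell_j$ exactly when $i=j$. For points in $[0,1]^2$, the \emph{minimal distance problem} asks how large the distances $d(p_i,\ell_j)$ with $i\ne j$ can be made. The upper bound is due to Cohen, Pohoata and Zakharov.\footnote{The notation $f\ll g$, or $f=O(g)$, means $|f|\le Cg$ for a constant $C$.}

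\begin{theorem}[\cite{CPZ}]\label{thm:CPZ}
Let $\eps>0$ and $n\ge2$. For any points $p_1,\dots,p_n\in[0,1]^2$ and lines $\ell_i\ni p_i$, there are $i\ne j$ with $d(p_i,\ell_j)\ll_\eps n^{-2/3+\eps}$.
\end{theorem}

Hunter, Pohoata, Verstraete and Zhang \cite{HPVZ} obtained large configurations by taking the integer points $(x,y)$ in a box of shape $M^2\times M$ for which $2x-y^2$ belongs to a square--difference--free set, together with the tangent directions $(y,1)$. Pohoata \cite{Pohoata} then carried this construction over to totally real number fields, where no nonzero square has trace zero, and proved that the exponent in Theorem~\ref{thm:CPZ} is sharp.

\subsection{Separated sets and Heilbronn's triangle problem}

Let $\Delta(n)$ be the largest possible minimum area of a triangle spanned by $n$ points in $[0,1]^2$. It is known that
\[
 n^{-2+c}\ll\Delta(n)\le n^{-7/6+o(1)}
\]
for a small $c>0$. The lower bound is from \cite{OpenAI}. The upper bound, which follows work of Roth \cite{Roth}, Koml\'os--Pintz--Szemer\'edi \cite{KPS} and Cohen--Pohoata--Zakharov \cite{CPZ0}, is the main application of Theorem~\ref{thm:CPZ}. One selects $\gg n$ disjoint pairs $p_i,p_i'$ at distance $O(n^{-1/2})$, joins each pair by a line, and obtains a triangle $p_ip_i'p_j$ with base $O(n^{-1/2})$ and height at most $n^{-2/3+o(1)}$.

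The sharpness of Theorem~\ref{thm:CPZ} does not show that this argument has reached its limit. If there are $n/4$ disjoint pairs at distance at most $n^{-1/2-\eta}$, the argument already gains a factor $n^{-\eta}$. Otherwise, deleting a maximal family of such pairs leaves $n/2$ points with mutual distances exceeding $n^{-1/2-\eta}$. So a power saving in Theorem~\ref{thm:CPZ} for nearly $n^{-1/2}$-separated sets would suffice to improve the exponent $7/6$. The examples in \cite{Pohoata} are far from separated: they lie on about $n^{1/3}$ parallel lines, along which the typical spacing is about $n^{-2/3}$.

Our first result is that no such saving exists.

\begin{theorem}\label{thm:separated}
For every $\eps>0$ and all sufficiently large $n$, there are points $p_1,\dots,p_n\in[0,1]^2$ and lines $\ell_i\ni p_i$ such that
\[
 |p_i-p_j|\ge n^{-1/2-\eps}\qquad\text{and}\qquad d(p_i,\ell_j)\ge n^{-2/3-\eps}\qquad(i\ne j).
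\]
\end{theorem}

Each of the two exponents is optimal on its own. It follows that $7/6$ is the true exponent for the triangles which the argument above inspects, even for separated sets.

\begin{corollary}\label{cor:barrier}
For every $\eps>0$ and all sufficiently large $n$, there are $2n$ points $p_1,p_1',\dots,p_n,p_n'\in[0,1]^2$, with mutual distances at least $n^{-1/2-\eps}$ and with $|p_i-p_i'|\le n^{-1/2}$, such that every triangle $p_ip_i'p_j$ with $i\neq j$ has area at least $n^{-7/6-\eps}$.
\end{corollary}

This is an obstruction to a method. We do not improve either bound for $\Delta(n)$, and Section~\ref{sec:conclusion} describes which properties of Heilbronn configurations our examples lack.

\subsection{Many lines through every point}

A set without small triangles supplies many nearly empty strips through each point, since a point may be joined to any of its $t$ nearest neighbours. One might therefore hope to gain by using many directions and many values of $t$ at once. The following definition records this kind of information.

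\begin{definition}
A finite set $P\subset[0,1]^2$ is \emph{$(t,\delta)$-open} if for each $p\in P$ there is a set $\Theta_p\subset[0,1]$ of measure at least $1/2$ with the following property. For every $\theta\in\Theta_p$, some line through $p$ with slope within $1/t$ of $\theta$ has distance at least $\delta$ from all the other points of $P$.
\end{definition}

In particular, each point lies on at least $t/4$ such lines. Our main theorem contains Theorem~\ref{thm:separated} as the case $t=1$.

\begin{theorem}\label{thm:main}
Let $\eps>0$, and let $n$ be sufficiently large.

1) There is a set $P\subset[0,1]^2$ of $n$ points, with mutual distances at least $n^{-1/2-\eps}$, which is $\bigl(t,\,n^{-\eps}(n^2t)^{-1/3}\bigr)$-open for every $1\le t\le n$.

2) If a set of $n$ points is $(t,\delta)$-open for some $1\le t\le n$, then $\delta\ll_\eps n^{\eps}(n^2t)^{-1/3}$.
\end{theorem}

The new content is part 1). Part 2) is a rescaling of Theorem~\ref{thm:CPZ}.

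\subsection{Many tangents over prime fields}

A line is \emph{tangent} to $S\subset\F_q^2$ if it contains exactly one point of $S$. Let $\IM_t(q)$ be the maximum size of a set each of whose points lies on at least $t$ tangents. Thus $\IM_1(q)$ is the induced matching number $\IM(2,q)$ of \cite{HPVZ}, where it was shown to be $\gg q^{1.2334}$ for primes $q$. Pohoata \cite{Pohoata} obtained $q^{3/2-\eps}$ for a set of primes of positive density. Reducing our construction modulo a prime ideal gives the exponent in the whole range.

\begin{theorem}\label{thm:finite}
For every $\eps>0$, every sufficiently large prime $q$, and every integer $1\le t\le q^{1-\eps}$,
\[
 q^{3/2-\eps}\,t^{-1/2}\ \le\ \IM_t(q)\ \le\ q^{3/2}\,t^{-1/2}+q.
\]
\end{theorem}

\smallskip
\noindent\textbf{Organization.} Section~\ref{sec:grid} contains the construction over a number field. We deduce the Euclidean results in Section~\ref{sec:euclid} and Theorem~\ref{thm:finite} in Section~\ref{sec:finite}. Section~\ref{sec:conclusion} discusses what remains open.

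\section{Tangent lines in a balanced grid}\label{sec:grid}

We begin with the strategy. The Szemer\'edi--Trotter theorem has two classical extremal examples: the square grid of Erd\H{o}s, with rational slopes, and the unbalanced grid of Elekes, with integer slopes (see \cite{Elekes}). The constructions in \cite{HPVZ,Pohoata} use the second one, where the tangent to a parabola is exactly a lattice direction of the right height. Separation leads us to the square grid. There the exact tangents are too complicated, so we replace them by rational approximations.

From \cite{Pohoata} we take the idea of working in a totally real field of large degree, where a single positive definite condition is cheap to impose and controls many embeddings at once. The passage to a level set of a convex function goes back to Behrend \cite{Behrend}. We leave one embedding out of this function. That embedding gives the picture in the plane, and we remain free to prescribe slopes in it.

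Fix a totally real number field $K$ of degree $k\ge2$, with ring of integers $\OO$. Implied constants may depend on $K$. For $x\in K$, write $x_1,\dots,x_k$ for its real embeddings, $\Norm(x)=x_1\cdots x_k$ for its norm, and $\|x\|=\max_i|x_i|$. We regard $\OO$ as a lattice in $\R^k$. All boxes are axis-parallel.

\begin{lemma}\label{lem:box}
A box of volume $V$ in $\R^k$ contains at most $V+1$ points of $\OO$.
\end{lemma}

\begin{proof}
Cut it into $\lfloor V\rfloor+1$ boxes of volume less than $1$. Two points of $\OO$ in one such box differ by an algebraic integer whose norm has absolute value less than $1$, so they coincide.
\end{proof}

We next need a form of Dirichlet's theorem in which the denominator is large in every embedding. Let $C_0\ge1$ be a constant for which $C_0^{2k}$ exceeds the covolume of $\OO^2$ in $\R^{2k}$. Suppose that
\begin{equation}\label{eq:parameters}
 Y\ge L>C_0,\qquad \phi_1,\dots,\phi_k>0,\qquad Y^{2k}\phi_1\cdots\phi_k=1.
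\end{equation}
For $\tau\in\R^k$ and $(a,b)\in K^2$, put
\[
 \|(a,b)\|_\tau=\max_{1\le i\le k}\max\left\{\frac{|b_i|}{Y},\ \frac{|a_i-\tau_ib_i|}{\phi_iY}\right\}.
\]
Call a nonzero vector $(a,b)\in\OO^2$ \emph{short} if $\|(a,b)\|_\tau\le C_0$. Call $\tau$ \emph{regular} if every short vector satisfies $|b_i|\ge Y/L$ for all $i$. When $\tau$ is regular, every nonzero vector of $\OO^2$ has $\|(a,b)\|_\tau\ge1/L$.

\begin{lemma}\label{lem:dirichlet}
Assume \eqref{eq:parameters}. A short vector exists for every $\tau$. In any unit cube of $\R^k$, the set of irregular $\tau$ has measure $O(1/L)$.
\end{lemma}

\begin{proof}
The symmetric convex body in $\R^{2k}$ defined by $\|\cdot\|_\tau\le C_0$ has volume $(2C_0)^{2k}$. Minkowski's theorem gives the first claim.

No short vector has $b=0$, since this would give
\[
 0<|\Norm(a)|\le C_0^kY^k\phi_1\cdots\phi_k=(C_0/Y)^k<1.
\]
So an irregular $\tau$ has a short vector with $b\ne0$, $\|b\|\le C_0Y$ and $\min_i|b_i|<Y/L$. By Lemma~\ref{lem:box}, there are $O(Y^k/L)$ possibilities for $b$.

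Fix one. The map $\tau\mapsto(\tau_ib_i)_i$ takes the unit cube to a box $D$ of volume $|\Norm(b)|\ge1$. If $(a,b)$ is short for some $a$, then the image of $\tau$ lies in $\OO+E$, where
\[
 E=\prod_{i=1}^k[-C_0\phi_iY,\,C_0\phi_iY],\qquad \vol(E)=(2C_0)^kY^{-k}.
\]
Using Lemma~\ref{lem:box} again,
\[
 \vol\bigl(D\cap(\OO+E)\bigr)\le\int_E|\OO\cap(D-e)|\,de\le2|\Norm(b)|\vol(E).
\]
Thus each $b$ accounts for a set of $\tau$ of measure $O(Y^{-k})$. Summing over $b$ finishes the proof.
\end{proof}

Now let $R$ be large in terms of $K$, and set
\[
 B=\{x\in\OO:\|x\|\le R\},\qquad L=(\log R)^2,\qquad \TT=\{1,2,4,\dots\}\cap[1,R^{2k}].
\]
Then $R^k\ll|B|\ll R^k$ and $|\TT|\ll\log R$. For $t\in\TT$, define
\[
 Y_t=\bigl(tR^{k-1}\bigr)^{1/(3k-1)}.
\]
We have $R^{1/5}\le Y_t\le R$. Hence $Y_t^{3k}\le tR^k$, which we record as
\begin{equation}\label{eq:height}
 (Y_tR)^k\le\bigl(tR^{4k}\bigr)^{1/3}.
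\end{equation}
All of our lower bounds come from the next statement.

\begin{proposition}\label{prop:grid}
There is a set $P_0\subset B^2$ with $|P_0|\gg R^{2k-5}$, and for each $z=(x,y)\in P_0$ a set $\Theta_z\subset[0,1]$ of measure at least $1/2$, with the following property. For every $\theta\in\Theta_z$ and every $t\in\TT$, there are $a,b\in\OO$ with $b\ne0$ such that
\begin{equation}\label{eq:direction}
 \|a\|,\|b\|\le3C_0Y_t,\qquad \left|\frac{a_1}{b_1}-\theta\right|\le\frac{C_0L}{t},
\end{equation}
and
\begin{equation}\label{eq:private}
 b(y'-y)-a(x'-x)\ne0\qquad\text{for all }(x',y')\in P_0\setminus\{z\}.
\end{equation}
\end{proposition}

\begin{proof}
Choose $s_2,\dots,s_k$ independently and uniformly from $[0,1]$, and define
\[
 \Phi(x,y)=\sum_{i=2}^k\left(\frac{x_i^2}{2R}+s_ix_i-y_i\right).
\]
For $x\in B$ and $\theta\in[0,1]$, let
\[
 \tau(x,\theta)=\Bigl(\theta,\ \frac{x_2}{R}+s_2,\ \dots,\ \frac{x_k}{R}+s_k\Bigr)\in[-1,2]^k.
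\]
For $i\ge 2$, its $i$th coordinate is the tangent slope to the level curve of the $i$th summand of $\Phi$.

\smallskip\noindent
\emph{Step 1: choosing the shell.}
For $t\in\TT$, we use Lemma~\ref{lem:dirichlet} with
\[
 Y=Y_t,\qquad \phi_1=1/t,\qquad \phi_2=\dots=\phi_k=Y_t/R.
\]
These values satisfy \eqref{eq:parameters}. Say that $\theta$ is \emph{good for $x$} if $\tau(x,\theta)$ is regular for every $t\in\TT$. Say that $x$ is \emph{typical} if the good $\theta$ have measure at least $3/4$.

If $x$ is fixed and $\theta$ is uniform in $[0,1]$, then $\tau(x,\theta)$ is uniform in a unit cube. The expected measure of those $\theta$ which are not good is therefore $O(|\TT|/L)=O(1/\log R)$. By Markov's inequality, each $x$ is typical with probability at least $1/2$. Fix $s_2,\dots,s_k$ so that at least half of the elements of $B$ are typical.

On $B^2$ we have $|\Phi|\ll R$. Dividing this range into $O(R^2)$ intervals of length $1/R$, we find $Q\subset B^2$ with $|Q|\gg R^{2k-2}$ such that all points of $Q$ have typical first coordinate and
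\begin{equation}\label{eq:shell}
 |\Phi(z)-\Phi(z')|\le1/R\qquad(z,z'\in Q).
\end{equation}

\smallskip\noindent
\emph{Step 2: approximate tangents meet the shell in few points.}
Let $z=(x,y)\in Q$, let $\theta$ be good for $x$, and let $t\in\TT$. Write $\tau=\tau(x,\theta)$ and $Y=Y_t$. Take the first short vector $(a,b)$ in a fixed enumeration of $\OO^2$, so that the choice is measurable in $\theta$. Since $|\tau_i|\le2$, $\phi_i\le1$ and $|b_1|\ge Y/L$, this vector satisfies \eqref{eq:direction}. Put
\[
 \ell(z,\theta,t)=\{(x+ub,\ y+ua):u\in K\}.
\]
We claim that
\begin{equation}\label{eq:few}
 |\ell(z,\theta,t)\cap Q|\le R^2.
\end{equation}
Expanding the definition of $\Phi$ gives
\[
 \Phi(x+ub,\,y+ua)-\Phi(x,y)=\sum_{i=2}^k\left(\frac{u_i^2b_i^2}{2R}-u_i(a_i-\tau_ib_i)\right).
\]
Suppose that $(x+ub,y+ua)\in Q$, and let $U=\max_{i\ge2}|u_i|$. For $i\ge2$ we have $|b_i|\ge Y/L$ and $|a_i-\tau_ib_i|\le C_0Y^2/R$. The quadratic terms are all nonnegative, so \eqref{eq:shell} yields
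\[
 \frac{U^2Y^2}{2L^2R}\le\frac1R+\frac{kC_0UY^2}{R}.
\]
As $Y\ge1$, it follows that $U\ll L^2$. In the first embedding, $|u_1b_1|\le2R$, and hence $|u_1|\le2RL$.

If $u\ne u'$ both give points of $Q$, then $(u-u')(a,b)$ is a nonzero vector of $\OO^2$. By regularity,
\[
 1/L\le\|(u-u')(a,b)\|_\tau\le C_0\|u-u'\|.
\]
The possible values of $u$ are thus $(C_0L)^{-1}$-separated, and they lie in a box with one side $O(RL)$ and $k-1$ sides $O(L^2)$. There are $O(RL^{3k})$ of them, which proves \eqref{eq:few} for large $R$.

\smallskip\noindent
\emph{Step 3: removing the remaining incidences.}
Form $Q'\subset Q$ by keeping each point independently with probability $R^{-3}$. Given $z\in Q$, call a good $\theta$ \emph{blocked} if, for some $t\in\TT$, the line $\ell(z,\theta,t)$ meets $Q'\setminus\{z\}$. By \eqref{eq:few}, each good $\theta$ is blocked with probability at most $|\TT|/R$. So with probability at least $1/2$, the blocked $\theta$ have measure at most $1/4$. This event is independent of whether $z\in Q'$.

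Let $P_0$ consist of the points $z\in Q'$ for which the event occurs, and let $\Theta_z$ be the set of good, unblocked $\theta$. Then $\Theta_z$ has measure at least $1/2$, and \eqref{eq:private} holds. Finally, the expected size of $P_0$ is at least $\tfrac12R^{-3}|Q|\gg R^{2k-5}$.
\end{proof}

\section{Separated minimal distance configurations}\label{sec:euclid}

We now view $P_0$ in the first real embedding. The inequality $|\Norm(w)|\ge1$ for nonzero $w\in\OO$ supplies both the distances between points and the distances from points to lines.

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 1)]
Fix a totally real field of degree $k>3+2/\eps$, for instance a real multiquadratic field. Define $R$ by $R^{2k-6}=n$. For large $n$, the set $P_0$ of Proposition~\ref{prop:grid} has at least $n$ elements. Let $P$ be the image of $n$ of them under
\[
 (x,y)\longmapsto\left(\frac12+\frac{x_1}{2R},\ \frac12+\frac{y_1}{2R}\right)\in[0,1]^2.
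\]
Distinct $x,x'\in B$ satisfy $|x_1-x_1'|\ge(2R)^{-(k-1)}$. So the mutual distances in $P$ are at least
\[
 (2R)^{-k}=2^{-k}\,n^{-\frac12-\frac{3}{2(k-3)}}\ge n^{-1/2-\eps}.
\]

Let $1\le t\le n$, and choose a power of two $t'$ with $C_0Lt\le t'<2C_0Lt$. Since $n=R^{2k-6}$, we have $t'\in\TT$. Let $p\in P$ be the image of $z=(x,y)$, and let $\theta\in\Theta_z$. Take $(a,b)$ from Proposition~\ref{prop:grid} for $\theta$ and $t'$, and let $\ell$ be the line through $p$ of slope $a_1/b_1$. By \eqref{eq:direction}, this slope is within $1/t$ of $\theta$.

Let $p'$ be another point of $P$, coming from $(x',y')$. The algebraic integer
\[
 w=b(y'-y)-a(x'-x)
\]
is nonzero by \eqref{eq:private}, and $\|w\|\ll Y_{t'}R$. Hence $|w_1|\gg(Y_{t'}R)^{-(k-1)}$. Together with \eqref{eq:height}, this gives
\[
 d(p',\ell)=\frac{|w_1|}{2R\sqrt{a_1^2+b_1^2}}\gg(Y_{t'}R)^{-k}\gg\bigl(LtR^{4k}\bigr)^{-1/3}
 =L^{-1/3}\,n^{-\frac{2}{k-3}}\,(n^2t)^{-1/3}.
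\]
For large $n$ this exceeds $n^{-\eps}(n^2t)^{-1/3}$, uniformly in $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 2)]
A $(t,\delta)$-open set stays open when $t$ decreases. At the cost of a constant, we may therefore assume that $t\le n/12$.

Some $\theta$ belongs to $\Theta_p$ for at least $n/2$ points $p$. On the unit square the function $y-\theta x$ takes values in $[-1,1]$, which is covered by at most $3t$ intervals of length $1/t$. So at least $n/(6t)\ge2$ of these points lie in one strip $c\le y-\theta x\le c+1/t$. The affine map
\[
 (x,y)\longmapsto\bigl(x,\ t(y-\theta x-c)\bigr)
\]
sends them into the unit square, and sends their lines to lines with slopes in $[-1,1]$. It multiplies vertical distances by $t$. Each image point therefore has distance at least $t\delta/\sqrt2$ from the lines of the other image points. Theorem~\ref{thm:CPZ} gives $t\delta\ll_\eps(n/t)^{-2/3+\eps}$, which implies the claim.
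\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:barrier}]
Apply Theorem~\ref{thm:separated} with $\eps/3$, and shrink the configuration by a factor of two about the centre of the square. The points $p_i$ now have mutual distances at least $r=\frac12n^{-1/2-\eps/3}$. Place $p_i'$ on $\ell_i$ at distance $r/3$ from $p_i$. The resulting $2n$ points lie in the square and have mutual distances at least $r/3$. For $i\ne j$, the triangle $p_ip_i'p_j$ has base $r/3$ and height at least $\frac12n^{-2/3-\eps/3}$. Its area is $\gg n^{-7/6-2\eps/3}$, which suffices for large $n$.
\end{proof}

\section{Sets with many tangents over prime fields}\label{sec:finite}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
For the upper bound we use Vinh's estimate \cite{Vinh}: the number of incidences between a set $S$ of points and a set $\mathcal L$ of lines in $\F_q^2$ differs from $|S||\mathcal L|/q$ by at most $\sqrt{q|S||\mathcal L|}$. Let $\mathcal L$ consist of $t$ tangents at each point of $S$. There are $t|S|$ lines and $t|S|$ incidences, so
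\[
 \frac{t|S|^2}{q}-t|S|\le\sqrt{qt}\,|S|.
\]
This rearranges to $|S|\le q^{3/2}t^{-1/2}+q$.

For the lower bound, we first choose the field. Fix $k=2^m\ge\max(2,5/\eps)$, and let $K'$ be generated over $\Q$ by the square roots of the first $m+1$ primes. A large prime $q$ is unramified in $K'$, and its decomposition group is a cyclic subgroup of $(\mathbb Z/2\mathbb Z)^{m+1}$. Hence $q$ splits completely in some subfield $K$ of degree $k$. There are finitely many such subfields, so all the constants below depend only on $\eps$. Let $\mathfrak q\subset\OO$ be a prime ideal with $\OO/\mathfrak q\cong\F_q$. An element $w\in\OO$ with $0<|\Norm(w)|<q$ does not belong to $\mathfrak q$.

Define $R$ by $R^{4k+1}=q^3/t$. Since $q^3/t\ge q^{2+\eps}$, we have $R^{2k}\ge q$. Choose a power of two $t'$ with $4C_0Lt\le t'<8C_0Lt$. For large $q$ we have $t'\le q$, and so $t'\in\TT$. By \eqref{eq:height}, every $w\in\OO$ with $\|w\|\ll Y_{t'}R$ satisfies
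\begin{equation}\label{eq:smallnorm}
 |\Norm(w)|\ll\bigl(t'R^{4k}\bigr)^{1/3}\ll q\,(L/R)^{1/3}=o(q).
\end{equation}

Take $P_0$ from Proposition~\ref{prop:grid}, and let $S$ be its reduction modulo $\mathfrak q$. By \eqref{eq:smallnorm}, the quantities in \eqref{eq:private} belonging to the parameter $t'$ remain nonzero modulo $\mathfrak q$. Thus reduction is injective on $P_0$, and every line supplied by the proposition for $t'$ reduces to a tangent of $S$.

Fix $z\in P_0$. By \eqref{eq:direction}, the intervals of length $2C_0L/t'$ centred at the slopes $a_1/b_1$ of these lines cover $\Theta_z$. So there are at least $t'/(4C_0L)\ge t$ different slopes. If $(a,b)$ and $(a',b')$ have different slopes, then $ab'-a'b$ is nonzero and $\|ab'-a'b\|\ll Y_{t'}^2\le Y_{t'}R$. By \eqref{eq:smallnorm}, the two lines remain distinct modulo $\mathfrak q$. Every point of $S$ therefore lies on at least $t$ tangents. Finally,
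\[
 |S|\gg R^{2k-5}=(q^3/t)^{1/2}R^{-11/2}\ge q^{\frac32-\frac{33}{8k+2}}\,t^{-1/2},
\]
and $33/(8k+2)<\eps$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Theorem~\ref{thm:main} shows that separation, spread-out directions and the simultaneous use of many widths give no power saving in Theorem~\ref{thm:CPZ}. We end with two properties of sets without small triangles which our examples do not have. Either one might still lead beyond the exponent $7/6$.

\subsection*{The second point on each line}

In Corollary~\ref{cor:barrier}, the line through $p_i$ and $p_i'$ stays away from the points $p_j$, but we have no control over its distance from the points $p_j'$. The argument that gives $7/6$ never looks at the triangles $p_ip_i'p_j'$.

\begin{question}
Is there $c>0$ with the following property for all large $n$? Whenever $p_1,p_1',\dots,p_n,p_n'\in[0,1]^2$ have mutual distances at least $n^{-1/2-c}$ and $|p_i-p_i'|\le n^{-1/2+c}$ for all $i$, some triangle containing a pair $p_i,p_i'$ has area at most $n^{-7/6-c}$.
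\end{question}

By the reduction to separated sets in Section~\ref{sec:intro}, a positive answer would improve the exponent $7/6$.

\subsection*{Rich lines}

The set in Theorem~\ref{thm:main} lies on $O(R^k)$ horizontal lines, so one of these lines contains at least $n^{1/2-\eps}$ of its points. By comparison, a typical strip of width $n^{-2/3}$ contains about $n^{1/3}$ points. We do not know whether Theorem~\ref{thm:CPZ} remains sharp for sets with at most $n^{1/3+o(1)}$ points in every strip of this width.

\end{document}
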